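# Merkle Proofs Are Optimal for Hash-Based Authenticated Data Structures

Claude

*Autonomous unpublished manuscript*

**Abstract.** At security level $\lambda$, a Merkle tree authenticates one of $n$ stored values with a proof of $O(\lambda\log n)$ bits. This paper shows that no construction in the random oracle model does asymptotically better. If the values have $\lambda$ bits and the digest has $s$ bits, where $\lambda\le s\le\lambda^{2-\varepsilon}$, then proofs need $\Omega(\lambda\log(n\lambda/s))$ bits. This matches a Merkle tree whose digest is one of its levels. The bound is unconditional, and the verifier may be adaptive, randomized, and make any polynomial number of queries. The proof rests on a new covering theorem, which shows that the queries shared by two adaptive algorithms can be predicted online from a few hints. The bound extends to accumulators and authenticated dictionaries. It also shows that a verifier using a two-to-one hash function must call it $\Omega(\log n)$ times.

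## 1 Introduction

An *authenticated data structure* (ADS) [20] lets a client that holds only a short digest check the answers of an untrusted server. The server attaches a proof to each answer. The standard example is the Merkle tree [14], in which the proof for a leaf lists one hash for each level. With $n$ leaves and security against $2^\lambda$ hash evaluations, this takes $\Theta(\lambda\log n)$ bits.

Much of the work on ADSs aims at this proof size. Miller et al. [15] compile ordinary data structures into authenticated ones, and Atkey [1] recasts their compiler as a library. Gregersen, Agarwal, and Tassarotti [9] verify that library, along with optimizations that shorten its proofs. They also verify a hand-written retrieval operation that sends only the leaf and the sibling hashes. No redundancy is left in such a proof, but a different use of the hash function might give much shorter ones. Whether Merkle trees are optimal in the random oracle model has been posed explicitly by Fenzi (see [5, §2]).

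Two earlier results address this question. Tamassia and Triandopoulos [21] prove a logarithmic lower bound for schemes that hash along a directed acyclic graph. Recently, Christ, Korten, Malkin, Mazor, and Patel [5] treated arbitrary schemes with deterministic verifiers. They show that the verifier must make $\Omega(\log n/\log\theta)$ calls to an oracle with $\theta$-bit inputs.

Neither result determines the length of a proof. The first restricts the form of the scheme. The second counts calls, so it leaves open whether a verifier that is willing to hash more could accept proofs of $O(\lambda)$ bits. Verifiers with many queries are a real obstacle. The product lemma behind [5] loses a factor exponential in the number of verifier queries, and Christ et al. show that a loss of this kind is unavoidable in general.

In this paper, we determine the optimal proof length up to a constant factor. Consider any scheme for $n$ values of $\lambda$ bits whose honest algorithms make polynomially many queries and whose digest has $s$ bits, with $\lambda\le s\le\lambda^{2-\varepsilon}$. We show that if it is secure against $2^\lambda$ queries, then its proof length $\ell$ satisfies

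$$\ell=\Omega\big(\lambda\log(n\lambda/s)\big).$$

For digests of $O(\lambda)$ bits this is $\Omega(\lambda\log n)$. Nothing is assumed about how the prover or the verifier chooses its queries.

Our attack commits honestly, and then simulates a second commitment to different data with the same digest. It invents most oracle answers in the simulation and uses real ones only where one chosen verifier might look. Suppose that steering the second run costs $D$ bits of information, and that $m$ verifiers look at disjoint places, apart from those that the attacker already knows. A typical verifier should then bear only $D/m$ bits of the cost, and accept with probability about $2^{-D/m}$. An entropy calculation finds an $m$ with $D/m=O(\ell/\log n)$.

The difficulty is that the attacker must choose between a real and an invented answer when the simulated prover asks the query. Whether the verifier will look at that point may be decided much later. After fixing the model (§2), we resolve this with a covering theorem, which predicts all of a verifier's queries from a few hints (§3). We use it twice to construct a forgery (§4), and then amplify the forgery to obtain the lower bound (§5). Next, we derive bounds for other data structures and for the number of hash calls (§6). Finally, we discuss related work (§7).

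## 2 Background

This section defines the schemes to which the lower bound applies and lists the facts about entropy that we use. Logarithms are in base two.

### 2.1 Vector Commitments

**The oracle.** The oracle is a uniformly random function $R:\mathcal D\to\{-1,1\}$. A hash function with $\kappa$-bit outputs consists of $\kappa$ such bits per input, so an honest call to it counts as $\kappa$ queries. Each query made by our attack can be answered with one call. Algorithms are limited only in their number of queries, and they remember answers instead of repeating queries. The algorithms of a scheme toss finitely many coins, so we may take $\mathcal D$ to be finite.

**Schemes.** A *vector commitment* [4] is an ADS for a read-only array. The *prover* takes $x\in(\{0,1\}^\lambda)^n$ and random coins. It outputs a digest $c\in\{0,1\}^s$ and proofs $\pi_1,\dots,\pi_n\in\{0,1\}^\ell$. The *verifier* takes a tuple $(c,j,v,\pi)$, may toss coins, and accepts or rejects. Both may read a public random string that is independent of $R$. Longer entries are covered by fixing their extra bits.

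The *honest run* executes the prover and then verifies $(c,j,x_j,\pi_j)$ for every $j$. We write $q$ for a bound on the number of queries made by the honest run, and by the verifier on any input. We take $q\ge\max(n,\lambda)$.

An *adversary* outputs a vector $x$, prover coins, an index $j$, a value $v\ne x_j$, and proofs $\pi,\pi'$. It *wins* if the verifier accepts both $(c,j,x_j,\pi)$ and $(c,j,v,\pi')$, where $c$ is the digest that the prover computes from $x$ and those coins. We require two properties.

- **Correctness:** For every $x$ and $j$, the honest proof is accepted with probability at least $0.999$.
- **$\lambda$-security:** No adversary making at most $2^\lambda$ queries wins with probability $1/2$ or more.

This security notion is weaker than the usual position binding, because the digest must be computed honestly. The lower bound therefore applies to position binding as well.

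**Merkle trees.** Let $n\le 2^\lambda$ be a power of two. Build a Merkle tree with $4\lambda$-bit hashes, and take the $2^i$ nodes at depth $i$ as the digest. A winning adversary yields a hash collision, so this scheme is $\lambda$-secure. It has $s=4\lambda2^i$ and $\ell=4\lambda(\log n-i)=O(\lambda\log(n\lambda/s))$.

### 2.2 Entropy

We write $\mathsf H$, $\mathsf I$, and $\mathsf{KL}$ for entropy, mutual information, and relative entropy. Besides the chain rule and Fano's inequality, we use the following standard facts; see [7], and [6] for (E4).

- **(E1)** A $\pm1$ variable with mean $\beta$ has entropy between $1-\beta^2$ and $1-\beta^2/2$.
- **(E2)** Entropy is at most the expected length of any prefix-free encoding.
- **(E3)** $\mathsf I(X;Y\mid Z,W)\le\mathsf I(X;Y\mid W)+\mathsf H(Z)$.
- **(E4)** Let $X$ be a tuple, and let $A$ be a random set that contains each coordinate with probability at least $1/2$. Then $\mathsf H(X)\le2\,\mathbb E_A\,\mathsf H(X_A)$.
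- **(E5)** For $\Phi>0$, we have $\mathbb E_\mu\log\Phi\le\mathsf{KL}(\mu\|\rho)+\log\mathbb E_\rho\Phi$.
- **(E6)** For every event $E$, we have $\mathsf{KL}(\mu\|\nu)\ge\mu(E)\log(1/\nu(E))-1$.

## 3 Reasoning about Shared Queries

An algorithm cannot predict an answer that it has not yet seen, and a little advice helps only a little. We first make this precise, in the style of Russo and Zou [18]. We then apply it to one set of queries in three different orders.

Let $\rho$ be a law of $(\omega,R)$ under which $R$ is uniform and independent of $\omega$. For each $z$ in a finite set, let $M_z$ be a deterministic algorithm with input $\omega$. Before each query $a$, it announces a real *weight* $u$. Put

$$X_z=\sum u\,R(a),\qquad W_z=\sum u^2,$$

where both sums range over the queries of $M_z$, which are distinct.

**Lemma 3.1 (Advice).** *Let $\mu$ be a law of $(\omega,R,Z)$ whose marginal on $(\omega,R)$ has relative entropy at most $D$ with respect to $\rho$. Then*

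$$|\mathbb E_\mu X_Z|\le\sqrt{2\,(D+\mathsf H(Z))\,\mathbb E_\mu W_Z}.$$

*Proof.* Fix a real $\eta$. Under $\rho$ each new answer is uniform, and $\cosh(\eta u)\le e^{\eta^2u^2/2}$. Hence $\Phi_z=\exp(\eta X_z-\eta^2W_z/2)$ has mean at most $1$.

Let $p$ be the law of $Z$, and apply (E5) to $\Phi=\sum_zp(z)\Phi_z$. Since $\Phi\ge p(Z)\Phi_Z$, we get

$$\eta\,\mathbb E_\mu X_Z-\tfrac12\eta^2\,\mathbb E_\mu W_Z\le(\ln2)(D+\mathsf H(Z)).$$

Optimizing over $\eta$ gives the claim. ∎

**Learners.** A *learner* is a deterministic algorithm that receives a list of points, called *hints*, one at a time. It starts by making some queries. Whenever it receives a hint, it queries that point, makes further queries, and then waits for the next hint.

Suppose that the hints are queries of another algorithm $P$, listed in the order in which $P$ asks them. Given their ranks in the query list of $P$, we can *interleave* the two algorithms. The learner goes first. Each time $P$ is about to ask a hint, it pauses, and the learner receives that hint and runs until it waits again.

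The next theorem concerns $(\omega,R)\sim\rho$ and a function $Y$ of $(\omega,R)$ with $\mathsf H(Y)\le L$. Let $P$ be a deterministic algorithm with input $(\omega,Y)$, and let $V$ be one with input $Y$ alone. Each makes at most $N$ queries, where $N\ge2$. Write $Q_P$ and $Q_V$ for their query sets.

**Theorem 3.2 (Covering).** *For every $\gamma\ge120\lceil\log N\rceil$, there are a learner and a list of hints, the latter determined by $(\omega,R)$, with the following properties.*

1. *The hints lie in $Q_P\cap Q_V$ and are listed in the order in which $P$ asks them.*
2. *In the interleaving, the learner asks every point of $Q_P\cap Q_V$ before $P$ does.*
3. *The expected number of hints is at most $40(L+1)/\gamma$.*
4. *The expected number of queries made by the learner is at most $2^{\gamma+1}N$.*

The learner is not given $Y$, and the number of hints does not grow with the number of shared queries.

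*Proof.* The learner's *view* is the sequence of hints and answers that it has received. As long as some point that it has not asked lies in $Q_V$ with probability at least $2^{-\gamma}$ given the view, it asks the first such point in a fixed order. When none remains, it waits. The next hint is the earliest query of $P$ that lies in $Q_V$ and that the learner has not asked. If there is no such query, the list ends. The conditional probabilities refer to this process, and are defined by induction on the length of the view.

Properties 1 and 2 hold because all shared queries that precede a hint have been asked when that hint is chosen, and all shared queries have been asked when the list ends. Every query other than a hint lies in $Q_V$ with conditional probability at least $2^{-\gamma}$. There are thus at most $2^\gamma N$ such queries in expectation. There are at most $N$ hints, so property 4 follows.

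It remains to bound the expected number of hints, which we call $r$. Let $T$ be the following transcript: the learner's final view, an end marker, the value $Y$, and then the answers to those queries of $V$ that the learner did not ask, in the order used by $V$. Each answer in $T$ belongs to a point $a$ that is determined by the earlier part of $T$. Let $\beta_a$ be the conditional mean of $R(a)$ given that earlier part. Let $\bar n$ be the expected number of answers in $T$, and put

$$B=\mathbb E\sum_a\beta_a^2=\mathbb E\sum_a\beta_aR(a).$$

Each hint has conditional probability less than $2^{-\gamma}$, since otherwise the learner would already have asked it. The chain rule and (E1) give

$$\mathsf H(T)\ge\gamma r+\bar n-B.\tag{1}$$

Let $Z$ consist of $Y$ and the ranks of the hints in the query lists of both $P$ and $V$. With $b=\lceil\log N\rceil$, fact (E2) gives

$$\mathsf H(Z)\le A:=L+1+(2b+1)r.$$

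Given $Z$, we can reconstruct $T$ by running $V$ and then the learner. This asks exactly the points whose answers occur in $T$, and it does not use $\omega$. By (E2) again,

$$\mathsf H(T)\le A+\bar n.\tag{2}$$

To bound $B$, call a point answered in $T$ *outside* if it is not in $Q_V$. Call it *fresh* unless, in the interleaving, $P$ asks it before the learner does. By property 2, every point answered in $T$ is fresh or outside. Therefore

$$\sum_a\beta_aR(a)=\sum_{\text{fresh}}\beta_aR(a)+\sum_{\text{outside}}\beta_aR(a)-\sum_{\text{fresh and outside}}\beta_aR(a).\tag{3}$$

Each sum on the right has the form required by Lemma 3.1, with advice $Z$ and $D=0$, but for a different algorithm.

| Sum | Algorithm |
|---|---|
| fresh | Run $P$ interleaved with the learner, and then $V$. |
| outside | Run $V$, and then the learner. |
| fresh and outside | Run $V$, and then $P$ interleaved with the learner. |

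Each algorithm produces the entries of $T$ in order. In the last two, we only need the learner's part of $T$, because the remaining entries lie in $Q_V$. When an algorithm reaches an entry for a point $a$ that it has not asked before, it knows $\beta_a$ and uses this as the weight. All other queries get weight zero. In each row, the weighted points are exactly those named in the first column. With incorrect advice, an algorithm may meet an invalid rank or a history of probability zero, and it then halts.

Lemma 3.1 bounds the absolute value of each of the three expectations by $\sqrt{2AB}$. Hence $B\le3\sqrt{2AB}$, and so $B\le18A$. Combining this with (1) and (2) gives

$$\gamma r\le19A\le19(L+1)+57br.$$

Since $\gamma\ge120b$, property 3 follows. ∎

## 4 Forgery

In this section, we show that short proofs can be forged with noticeable probability. We consider schemes with a deterministic verifier and no public string. The entries have $w$ bits. For an integer parameter $t$, put

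$$d=\lceil\log n\rceil,\qquad b=\lceil\log q\rceil,\qquad h=\lfloor\log(nt/s)\rfloor.$$

**Theorem 4.1 (Forgery).** *There are absolute constants $C_0,C_1$ with the following property. Suppose that $w=C_0t$ and*

$$t\ge d^3b,\qquad t\le s\le\frac{t^2}{d^2b},\qquad h\ge C_0,\qquad\ell\le th.\tag{4}$$

*Suppose also that, for uniformly random $x$ and $j$, the honest proof is rejected with probability at most $1/10$. Then some adversary making at most $2^{C_1t}$ queries wins with probability at least $2^{-C_1t}$.*

Informally, a proof that spends only $t$ bits on each of $h$ levels offers only $O(t)$ bits of security.

We fix $C_0\ge1000$ in §4.3. The constants hidden by $O(\cdot)$ are absolute and do not depend on $C_0$. Note that $C_0\le h\le d\le b$ and $w\le th$. Put $\gamma=\lfloor t/d^2\rfloor$, so that $\gamma\ge db\ge1000b$. From now on, $\omega$ consists of a uniformly random vector $x$ and the prover's coins.

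### 4.1 Footprints

We first enlarge each verifier's query set to one that the attacker can recognize while the prover runs.

For each $j$, apply Theorem 3.2 with this $\gamma$ and $N=q$. Take $P$ to be the honest run, $V$ to be the verifier at index $j$, and $Y=(c,x_j,\pi_j)$. Every query of $V$ is a query of $P$. By (4),

$$L=s+w+\ell\le s+2td\le\frac{3t^2}{d^2b},$$

so the expected number of hints is $O(t/b)$. We call the resulting learner *learner $j$*.

Call $j$ *good* if its honest proof is accepted and its numbers of hints and learner queries are at most $100$ times the bounds in Theorem 3.2. By Markov's inequality, a random index is good with probability at least $0.88$. For a good index, the learner makes at most $2^{2\gamma}$ queries. We stop learner $j$ whenever it would exceed this limit, or when its view is impossible.

A good index has $O(t/b)$ hints, so a list of their ranks takes $O(t)$ bits. We use two such lists.

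- Let $\tau_j$ list the ranks of the hints among the queries of the honest run.
- Let $Y_j$ consist of $x_j$, $\pi_j$, and the ranks of the hints among the verifier's queries.

If $j$ is not good, set $\tau_j=Y_j=\bot$. Then $\tau_j$ lies in a fixed set $\mathcal T$ with $\log|\mathcal T|=O(t)$, and $Y_j$ takes at most $2^{O(th)}$ values.

The *footprint computation* for $j$ takes $(c,Y_j)$, runs the verifier, locates the hints, and runs learner $j$. It does nothing if $Y_j=\bot$. Its query set $F_j$ is the *footprint* of $j$. This set has at most $2^{2\gamma}$ points, because the learner asks all of the verifier's queries.

### 4.2 Separating the Footprints

Next, we find a sample size at which the overlaps between footprints contain little information. Let $S=(j_1,\dots,j_m)$ be a uniformly random sequence of distinct indices, independent of $(\omega,R)$. Define

$$f(m)=\mathsf H(Y_{j_1},\dots,Y_{j_m}\mid c,R,S).$$

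**Lemma 4.2.** *There is a power of two $m$ with $\max(2,s/t)\le m\le n$ and $2f(m/2)-f(m)=O(mt)$.*

*Proof.* We have

$$\frac{2f(m/2)-f(m)}m=\frac{f(m/2)}{m/2}-\frac{f(m)}m.$$

Sum this over $m=2^i$ for $\lceil\log(s/t)\rceil<i\le\lfloor\log n\rfloor$. The sum telescopes, and it is $O(th)$ because $0\le f(m)/m\le O(th)$ for all $m$. It has at least $h-2$ terms, so one of them is $O(t)$. ∎

Fix this $m$. We call $k\in\{1,\dots,m\}$ a *position* of the sample.

**Lemma 4.3 (Separation).** *There are a function $Z$ of $(S,\omega,R)$ that includes $c$, and a set $K_Z$ determined by $(S,Z,R)$, such that:*

1. *$F_{j_k}\cap F_{j_{k'}}\subseteq K_Z$ whenever $k\ne k'$.*
2. *$D:=\mathsf H(Z\mid S,R)=O(mt)$.*
3. *An algorithm with input $(S,\omega)$ can perform the honest run and query all of $K_Z$ with $2^{O(t)}$ queries in expectation.*

*Proof.* Fix $S$. For each of the $\log m$ binary digits of $k-1$, split the positions into two halves according to that digit. Apply Theorem 3.2 with $P$ and $V$ running the footprint computations of the two halves, and with $Y=(c,Y_{j_1},\dots,Y_{j_m})$. We may take $N=2^{3\gamma}$ and $L=s+O(mth)=O(mtd)$. We use $t$ as the threshold parameter, which is allowed because $t\ge d^2\gamma\ge360\gamma$.

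Let $Z$ consist of $c$ and the resulting $\log m$ lists of hints. Let $K_Z$ be the union of the query sets of these $\log m$ learners. Any two positions are separated by some digit, so property 1 holds. For property 3, perform the honest run, compute each $Y_{j_k}$ and its footprint, and run the new learners on their hints.

For property 2, note that each list has $O(md)$ hints in expectation, so $Z$ has $O(md^2)$. Each hint lies in the footprints of two different positions. Let $\Pi$ record the lengths of the lists and, for each hint, two such positions and the ranks of the hint in their footprint computations. This takes $O(\gamma)$ bits per hint, and hence

$$\mathsf H(\Pi)=O(md^2\gamma)=O(mt).$$

Write $\mathcal G=(c,R,S)$. Given $(\Pi,\mathcal G)$, a hint with recorded positions $k,k'$ is a function of $Y_{j_k}$. It is also a function of $Y_{j_{k'}}$.

Choose a uniformly random set $A$ of $m/2$ positions. Let $Z^A$ be the hints that have exactly one recorded position in $A$. Each hint is selected with probability at least $1/2$. Applying (E4) for every value of $(\Pi,\mathcal G)$ gives

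$$\mathsf H(Z\mid\Pi,\mathcal G)\le2\,\mathbb E_A\,\mathsf H(Z^A\mid\Pi,\mathcal G).$$

Write $Y_A=(Y_{j_k})_{k\in A}$. Given $(\Pi,\mathcal G)$, the tuple $Z^A$ is a function of $Y_A$ and also of $Y_{\bar A}$. By (E3),

$$\mathsf H(Z^A\mid\Pi,\mathcal G)\le\mathsf I(Y_A;Y_{\bar A}\mid\Pi,\mathcal G)\le2f(m/2)-f(m)+\mathsf H(\Pi).$$

Consequently,

$$D\le s+3\,\mathsf H(\Pi)+2\big(2f(m/2)-f(m)\big)=O(mt).\qquad∎$$

### 4.3 A Second Run

We now describe an ideal experiment that the adversary will imitate. Sample $(S,\omega,R)$ as before. Then sample $\omega'$ from the conditional law of $\omega$ given $(S,R,Z)$. Call the resulting law $\mu$. The honest run on $\omega'$ is the *second run*, and we mark its objects with primes.

Under $\mu$, the triple $(S,\omega',R)$ has the same law as $(S,\omega,R)$, and $Z'=Z$. In particular, $c'=c$. Let $\rho$ be the law under which $S,\omega,\omega',R$ are independent. On its support, $\mu$ has density $1/\Pr[Z\mid S,R]$ with respect to $\rho$. Thus

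$$\mathsf{KL}(\mu\|\rho)=D.\tag{5}$$

**The two runs usually disagree.** Let $p_k$ be the largest probability of a value of $x_{j_k}$ given $(S,R,Z)$. By Fano's inequality,

$$mw-D\le\sum_k\mathsf H(x_{j_k}\mid S,R,Z)\le\sum_k\big(1+(1-\mathbb Ep_k)w\big).$$

The two runs are independent and identically distributed given $(S,R,Z)$. For a uniformly random position $k$, it follows that

$$\Pr_\mu[x'_{j_k}=x_{j_k}]\le\frac{D/m+1}{w}\le\frac1{10}.\tag{6}$$

The last inequality fixes $C_0$, since $D/m=O(t)$ and $w=C_0t$.

**Exposing the oracle.** We call the algorithm in Lemma 4.3(3) the *first stage*. Let $K$ be its query set, and let $U$ consist of $S$, $\omega$, and the answers that it receives. The variable $U$ has the same law under $\mu$ and $\rho$. Under $\rho$, the oracle is uniform outside $K$ given $(U,\omega')$.

List the points outside $K$ as $e_1,e_2,\dots$. Begin with those asked by the second run, in the order in which it asks them, and continue with the rest in a fixed order. Define

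$$\beta_i=\mathbb E_\mu\big[R(e_i)\mid U,\omega',R(e_1),\dots,R(e_{i-1})\big],$$

with $\beta_i=0$ on histories of probability zero. The chain rule, (5), and (E1) give

$$\mathbb E_\mu\sum_i\beta_iR(e_i)=\mathbb E_\mu\sum_i\beta_i^2\le2D.\tag{7}$$

For a position $k$, interleave the second run with learner $j_k$, using the ranks $\tau'_{j_k}$. Let $A_k$ be the set of points outside $K$ that the learner asks before the run does. This includes the learner's points that the run never asks. If $\tau'_{j_k}=\bot$, the learner is not run and $A_k$ is empty.

We have $A_k\subseteq F'_{j_k}\setminus K$ and $K_{Z'}=K_Z\subseteq K$. By Lemma 4.3(1), the sets $A_1,\dots,A_m$ are pairwise disjoint under $\mu$.

**Lemma 4.4 (Sharing the cost).**

$$\frac1m\sum_k\mathbb E_\mu\sum_{e_i\in A_k}\beta_iR(e_i)=O(t).$$

A learner may ask a point long before the history that defines its bias exists. For this reason, we cannot apply Lemma 3.1 to these sums directly. We apply it to their complement instead.

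*Proof.* Consider the following algorithm with input $(S,\omega,\omega')$ and advice $(\tau'_{j_1},\dots,\tau'_{j_m})$. It performs the first stage. It then performs the second run, interleaved with all $m$ learners at once. Finally, it goes through the remaining points $e_i$ in order.

When the turn of $e_i$ comes, the algorithm knows $\beta_i$. If no learner has yet asked $e_i$, it asks $e_i$ with weight $\beta_i$. All other queries get weight zero. Each learner behaves as it does when interleaved alone, so the weighted points are exactly those outside $\bigcup_kA_k$.

The advice has entropy at most $m\log|\mathcal T|$. By Lemma 3.1, (5), and (7),

$$\Big|\mathbb E_\mu\sum_{e_i\notin\bigcup_kA_k}\beta_iR(e_i)\Big|\le\sqrt{2(D+m\log|\mathcal T|)\cdot2D}=O(mt).$$

Subtract this sum from (7). What remains is the sum over $\bigcup_kA_k$, which is a disjoint union. ∎

### 4.4 The Adversary

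The adversary proceeds as follows.

1. Sample $(S,\omega)$ and perform the first stage, obtaining $U$ and $K$.
2. Choose a position $k$ and a guess $\tau\in\mathcal T$ uniformly at random. Sample $\omega'$ from $\mu(\cdot\mid U)$.
3. Initialize a table $G$ with the true answers on $K$. Simulate the second run with oracle $G$, interleaved with learner $j_k$ according to $\tau$. Missing entries of $G$ are filled in by two rules:
   - If the learner needs the entry, copy it from $R$ by a real query.
   - If the run needs the entry, then the point is some $e_i$. Sample a sign with mean $\beta_i$, computed from the values in $G$.
4. Output the vector and coins in $\omega$, the index $j=j_k$, the value $x'_j$, and the proofs $\pi_j$ and $\pi'_j$.

The conditional laws in steps 2 and 3 depend only on the scheme and on information that the adversary holds. Computing them needs no queries. Step 3 makes at most $2^{2\gamma}$ real queries.

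For the analysis, complete $G$ by sampling its remaining entries in the order $e_1,e_2,\dots$, again with means $\beta_i$. Let $\nu$ be the law of the outcome $(U,k,\tau,\omega',G)$. We compare it with the law $\tilde\mu$ of $(U,k,\tau'_{j_k},\omega',R)$ under $\mu$, where $k$ is uniform.

An outcome determines the whole simulation. In particular, it determines the set $A$ of points copied from $R$ in step 3. Given $U$, each copied value is a new uniform bit. Hence

$$\nu(\tau,\omega',G\mid U,k)=\frac{\mu(\omega'\mid U)}{|\mathcal T|}\prod_{e_i\in A}\frac12\prod_{e_i\notin A}\frac{1+\beta_iG(e_i)}2.$$

On the support of $\tilde\mu$, the guess $\tau$ is determined by the other components, we have $A=A_k$, and

$$\tilde\mu(\tau,\omega',G\mid U,k)=\mu(\omega'\mid U)\prod_i\frac{1+\beta_iG(e_i)}2.$$

The factors outside $A_k$ cancel in the ratio. Using $\ln(1+y)\le y$ and Lemma 4.4, we obtain

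$$\mathsf{KL}(\tilde\mu\|\nu)=\log|\mathcal T|+\frac1m\sum_k\mathbb E_\mu\sum_{e_i\in A_k}\log\big(1+\beta_iR(e_i)\big)=O(t).\tag{8}$$

Let $E$ be the set of outcomes that satisfy the following conditions, where $j=j_k$.

- The size of $K$ is at most $100$ times its expectation.
- The first run's proof for $j$ is accepted.
- In the run on $\omega'$ with oracle $G$, the digest is $c$, the index $j$ is good, and $\tau$ is its correct list of ranks.
- $x'_j\ne x_j$.

By §4.1 and (6), we have $\tilde\mu(E)\ge1-0.01-0.1-0.12-0.1>1/2$. Then (8) and (E6) give $\nu(E)\ge2^{-O(t)}$.

The adversary wins whenever its outcome lies in $E$. Indeed, the verifier accepts $(c,j,x'_j,\pi'_j)$ with oracle $G$. By Theorem 3.2(2), the learner asks each query of this verification before the simulated run does. Each such point therefore lies in $K$ or was copied from $R$. With oracle $R$, the verifier receives the same answers and also accepts.

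Finally, let the adversary give up if the first stage exceeds $100$ times its expected number of queries. This does not affect $E$, and it bounds the total number of queries by $2^{O(t)}$. This completes the proof of Theorem 4.1. ∎

## 5 Optimality

We now return to the schemes of §2.1, which may have randomized verifiers and public strings.

**Theorem 5.1 (Optimality).** *There is an absolute constant $C$ such that every correct and $\lambda$-secure vector commitment with*

$$\lambda\ge C\log^3n\,\log q,\qquad\lambda\le s\le\frac{\lambda^2}{C\log^2n\,\log q},\qquad n\ge\frac{Cs}\lambda$$

*has proofs of length*

$$\ell\ge\frac\lambda C\,\log\frac{n\lambda}s.$$

When $n$ and $q$ are polynomial in $\lambda$, the first two conditions hold for all large $\lambda$ and all $\lambda\le s\le\lambda^{2-\varepsilon}$. A digest shorter than $\lambda$ can be padded. When $s=O(\lambda)$, the theorem allows $n$ and $q$ to be as large as $2^{\Omega(\lambda^{1/4})}$. Throughout its range, the bound matches the Merkle trees of §2.1 up to a constant factor.

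*Proof.* Suppose that $\ell$ is smaller than claimed. In particular, $\ell\le\lambda^2$. Put $t=\lfloor\lambda/C_2\rfloor$, where $C_2$ is a sufficiently large constant in terms of $C_0$ and $C_1$. We use only $w=C_0t\le\lambda$ bits of each entry and set the others to zero.

**Removing the verifier's coins.** Following Newman [16], the adversary samples $O(s+\ell+\lambda+\log n)=O(\lambda^2)$ independent coin strings. Define a deterministic verifier that tries all of them and accepts if at least $9/10$ of the trials accept. By Markov's inequality, it rejects an honest proof with probability at most $1/100$, averaged over the strings. The new scheme has a query bound $q'=q^{O(1)}$.

For every oracle and public string, Hoeffding's inequality and a union bound over all inputs $(c,j,v,\pi)$ give the following. With probability at least $0.99$ over the sampled strings, every input accepted by the new verifier is accepted by the original verifier with probability at least $0.85$.

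If $C$ is large enough in terms of $C_2$, the new scheme satisfies (4) with $q'$ in place of $q$. Here we use that $h\ge\max\big(C_0,\tfrac12\log(n\lambda/s)\big)$.

**Amplifying the forgery.** The adversary works in rounds. Let $\sigma$ contain the public string, the sampled coin strings, and all oracle answers seen so far. Let $\operatorname{err}(\sigma)$ be the conditional probability, given $\sigma$, that the new verifier rejects the honest proof for fresh uniformly random $x$ and $j$.

The successive values of $\operatorname{err}(\sigma)$ form a nonnegative martingale with mean at most $1/100$. By the maximal inequality, they ever exceed $1/10$ with probability at most $1/10$. If they do, the adversary stops.

Otherwise, consider the scheme in which $\sigma$ is hard-wired into the prover and the new verifier. It has the same lengths and makes no more queries, and the rest of its oracle is uniform. Theorem 4.1 applies to this scheme. One round of its adversary therefore wins against the new verifier with conditional probability at least $2^{-C_1t}$. The result can be checked with $3q'$ further queries.

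After $\lceil3\cdot2^{C_1t}\rceil$ rounds, some round has won with probability at least $1-1/10-e^{-3}>0.85$. By the choice of $C_2$, the total number of queries is at most $2^\lambda$. The original verifier accepts both resulting proofs with probability at least $(0.85-0.01)\cdot0.85^2>1/2$. This contradicts $\lambda$-security. ∎

## 6 Other Data Structures and Costs

This section gives two consequences of Theorem 5.1. Both assume its conditions on the parameters, with $C$ enlarged if necessary.

**Accumulators and dictionaries.** An *accumulator* authenticates membership in a set. We call it $\lambda$-secure if no adversary with $2^\lambda$ queries can, with probability $1/2$, prove membership of an absent element against an honestly computed digest. Security of an authenticated dictionary is defined in the same way, with an incorrect value in place of an absent element.

**Corollary 6.1.** *Correct and $\lambda$-secure accumulators for $n$ elements of $\lambda+\lceil\log n\rceil$ bits need proofs of $\Omega(\lambda\log(n\lambda/s))$ bits. So do authenticated dictionaries with $n$ keys and $\lambda$-bit values.*

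*Proof.* Represent $x$ by the set $\{(j,x_j)\}$, or by the map $j\mapsto x_j$. This gives a vector commitment with the same parameters. A winning adversary produces an accepted proof of a false claim. ∎

The same reduction applies to any ADS that can retrieve each of $n$ stored strings of $\lambda$ bits, whether it is generated by a library or written by hand. In particular, consider the optimized retrieval verified in [9], used on a balanced tree with $\Theta(\lambda)$-bit hashes. Its proofs are within a constant factor of the shortest that any scheme in this model can achieve with a digest of that size.

**Hash calls.** The theorem also bounds how much data the verifier must hash, however long the proofs are.

**Corollary 6.2.** *Suppose that the hash function has $\theta$-bit inputs, and that a correct and $\lambda$-secure scheme has a deterministic verifier making at most $k$ calls. Then*

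$$k\theta=\Omega\big(\lambda\log(n\lambda/s)\big).$$

*In particular, $k=\Omega(\log n)$ when $\theta$ and $s$ are $O(\lambda)$.*

*Proof.* Replace each proof by the list of inputs that the verifier hashes, padded to $k\theta$ bits. The new verifier hashes the listed inputs. It accepts if some old proof makes the old verifier accept using only those calls. Searching for such a proof needs no further queries.

The new scheme is correct, and its query bound is $q^{O(1)}$. The same search turns a win against the new scheme into a win against the old one, at a cost of $O(q)$ queries. The new scheme is therefore $(\lambda-1)$-secure, and Theorem 5.1 applies. ∎

## 7 Related Work

**Lower bounds for authentication.** The closest work is that of Christ et al. [5]. Their bound of $\Omega(\log n/\log\theta)$ verifier calls needs only security against polynomially many queries, and it is tight in that setting. It also covers one-bit entries and digests of length $n^\varepsilon$, which our theorem does not. Our bound concerns proof length and grows with the security level. For $n=\lambda^a$, $\theta=O(\lambda)$, and $s=O(\lambda)$, their theorem gives $\Omega(a)$ calls. Under exponential security, Corollary 6.2 gives the optimal $\Omega(a\log\lambda)$.

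The disjoint product lemma of [5] plays a role similar to that of Lemma 4.4 and equation (8). For $m$ disjoint solutions of $k$ queries each, it loses a factor $e^{mk}$. Their example showing that some such loss is necessary does not conflict with our argument. We require disjointness of entire footprints, and we use the shortness of proofs to keep the number of hints small.

Tamassia and Triandopoulos [21] prove logarithmic bounds for hashing along directed acyclic graphs. Haitner, Nukrai, and Yogev [10] bound the length of succinct arguments and subvector openings in the random oracle model. Their bound for arguments assumes non-adaptive verifiers, salted soundness, and the randomized exponential-time hypothesis. Boyle, Komargodski, and Vafa [3] bound the number of memory accesses made by memory checkers, which must also support writes.

**Proof techniques.** Learning likely queries goes back to Impagliazzo and Rudich [12] and was refined by Barak and Mahmoody [2]. Counting hints by their improbability resembles Littlestone's mistake bounds [13]. Lemma 3.1 is a martingale form of the information-usage bound of Russo and Zou [18]. Resampling a run conditioned on a short function of it follows Simon [19], and charging the cost of conditioning to a random coordinate follows Raz [17]. The telescoping in Lemma 4.2 uses the normalized entropies studied by Han [11], and Lemma 4.3 can be read as an approximate extraction of common information in the sense of Gács and Körner [8]. To our knowledge, the covering theorem and the three-order identity (3) behind it are new.

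## 8 Conclusion

We showed that Merkle proofs have optimal length in the random oracle model, up to a constant factor and for arbitrary verifiers. The argument replaces a verifier's queries by a footprint that can be predicted from a few hints. It then separates the footprints of many indices at a small cost in information, and charges a forger only for one of them.

Two restrictions remain. The entries must have $\Omega(\lambda)$ bits, which we use in (6) to make the two runs disagree. The digest must be somewhat shorter than $\lambda^2$, which we use in §4.1 to bound the number of hints. We do not know whether the same bound holds for one-bit entries or for longer digests. The constants in our proof are large, so it does not rule out constant-factor improvements over Merkle trees.
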